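\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\PB}[2]{\{#1\,,\,#2\}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{On the Floquet theory of advection-diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

A scalar that is stirred by an incompressible velocity field $u$, and diffuses
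at a rate $\kappa>0$, obeys the equation
\begin{equation}\label{ad}
\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta .
\end{equation}
We consider it on $\bbT^2=(\bbR/2\pi\bbZ)^2$, with $u$ smooth and $T$-periodic
in time. The monodromy operator $M_u:\theta(0)\mapsto\theta(T)$ is compact on
$L^2(\bbT^2)$. A \emph{Floquet solution} is one whose initial value is a
generalized eigenvector of $M_u$ with non-zero eigenvalue. These are the
``strange eigenmodes'' of the mixing literature. Their use in describing
general solutions rests on two expectations:
\begin{itemize}
\item[(A)] The initial values of the Floquet solutions span a dense subspace
of $L^2$.
\item[(B)] No non-zero solution decays faster than every exponential.
\end{itemize}
Both are correct for steady flows, by Agmon's completeness theorem \cite{Ag},
and for periodic scalar parabolic equations in one space variable, by work of
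Chow, Lu and Mallet-Paret \cite{CLM}. Whether they hold in several variables is
a long-standing problem of Floquet theory; see Chapter 5 of Kuchment's book
\cite{Ku}. The positive results in \cite{Ku} and \cite{LH} need spectral gaps
much larger than those of the Laplacian on $\bbT^2$. Counterexamples were found
by Eden, Kalantarov and Zelik \cite{EKZ} for abstract equations, and by
Kostianko and Zelik \cite{KZ} for systems. To our knowledge both questions have
remained open for (\ref{ad}).

\medskip
Statement (B) has also been studied without periodicity. It expresses the
belief that diffusion keeps the scalar from becoming finer than the Batchelor
scale; see Miles and Doering \cite{MD}. Rowan \cite{Ro} constructed
superexponentially decaying solutions for a bounded velocity field on $\bbT^2$,
a Lipschitz one on $\bbT^3$, and a smooth one on $\bbT^4$. A related example
with a continuous drift is due to Krymskii, Logunov and Pagano \cite{KLP}. In
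these constructions each time interval has its own velocity field, designed for
the frequency that the solution has reached. A periodic field has to serve all
frequencies at once.

\medskip
We show here that (A) and (B) each fail for a dense set of smooth periodic
flows. The mechanism is pseudospectral. Borthwick and Uribe \cite{BU}
identified the twist condition of Trefethen and Chapman \cite{TC} with
H\"ormander's condition
\begin{equation}\label{hor}
\PB{\Re p}{\Im p}<0,
\end{equation}
and constructed pseudomodes localized at the points of phase space where it
holds. (For differential operators see \cite{Dav}, \cite{Z}, \cite{DSZ}.) Their
key observation is that, on the profile of a wave packet at such a point, the
operator acts as an annihilation operator. It therefore has a Gaussian in its
kernel, and it is surjective. We use both facts, in space-time, after
conjugating (\ref{ad}) by a rapidly decreasing weight. The kernel provides an
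approximate solution, and surjectivity removes the large part of the error.
What is left is so small that it can be absorbed by a smooth change in $u$.

The idea of chaining local solutions and absorbing the error in a coefficient
comes from the counterexamples to unique continuation of Pli\'s \cite{Pl},
Meshkov \cite{Me}, and Alinhac and Baouendi \cite{AB}. The new difficulty is
that the coefficient must be real, divergence-free and periodic.

Some things are not proved here. We construct special solutions, and do not
claim that all solutions of mean zero decay superexponentially. Our flows
depend on $\kappa$, and we do not know whether they can be taken
real-analytic.

\subsection{The main results}

Fix $\kappa>0$ and $T>0$. Let $\calV$ be the space of real, smooth,
divergence-free vector fields on $\bbT^2$ that are $T$-periodic in time, with
the $C^\infty$ topology in all variables.

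\begin{theorem}\label{I}
Let $N\geq 2$. For a dense set of $u\in\calV$, equation (\ref{ad}) has a real
smooth solution on $[0,\infty)\times\bbT^2$ such that, for some $C$ and all
$t\geq 0$,
\[
0<\norm{\theta(t)}_{L^2}\leq C e^{-t^N},\qquad
\frac{\norm{\theta(t)}_{H^{-1}}}{\norm{\theta(t)}_{L^2}}\leq C(1+t)^{-N}.
\]
\end{theorem}

The quotient on the right is the usual measure of the length scale of the
scalar. So this scale tends to zero although the diffusivity is fixed. By
duality we will obtain:

\begin{theorem}\label{II}
For a dense set of $u\in\calV$, the closed span of the initial values of the
Floquet solutions has infinite codimension in $L^2(\bbT^2)$.
\end{theorem}

In \S 2 we introduce the weight and the spaces of wave packets. The theorems
are proved in \S 3, apart from two technical estimates that are deferred to the
Appendix. Examples and further remarks are in \S\S 4 and 5.

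\section{Preliminaries}

\subsection{Setup and strategy}

After rescaling time we may assume $\kappa=1$. We write $X=(x,y)$ for points of
$\bbT^2$. Let $u^0\in\calV$ be a trigonometric polynomial in $(t,x,y)$, and let
$U(t,y)$ be the average over $x$ of its first component. We assume that
\begin{equation}\label{nondeg}
U(t,\cdot)\ \text{is non-constant for every } t.
\end{equation}
Such fields are dense in $\calV$. Indeed, the coefficient of $e^{iy}$ in $U$
traces a smooth curve in $\bbC$, and adding a small field
$(\Re(ae^{iy}),0)$ moves this curve off the origin.

We look for $u$ in the form
\begin{equation}\label{uw}
u=u^0+(-w_{xy},\,w_{xx}),
\end{equation}
with $w$ real, smooth and $T$-periodic. Then $u\in\calV$. Choose a real
trigonometric polynomial $g_0$ with $2\partial_xg_0=u^0_1-U$, and set
$g=g_0-w_y/2$. Then
\[
u-2\nabla g=(U,\ b_0+\Delta w),\qquad b_0=u_2^0-2\partial_yg_0 .
\]

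Next we choose the weight. Let $A(t)>0$ be the average over $y$ of $U_y^2$.
Define a real trigonometric polynomial $\chi(t,y)$ and a constant $\gamma>0$ by
\[
\chi_{yy}=\frac{A(t)-U_y^2}{4\max|U_y|},\qquad
\gamma=\frac{\min A}{4\max|U_y|}.
\]
Let $\delta=\min(1/100,1/N)$, and for $t>0$ put
\[
\tau(t)=(\gamma\delta t)^{1/\delta},\qquad h=\tau^{-\delta},\qquad
\Psi(t,y)=-\int_0^t\tau^2\,dt+\frac{\chi(t,y)}{h}.
\]
Thus $d\tau/dt=\gamma h\tau$. At time $t$ our solution will have frequency
$\tau$, and $h$ will be the semiclassical parameter.

With $\theta=e^{\Psi+g}\phi$, equation (\ref{ad}) becomes
\begin{equation}\label{eq}
P\phi+\calK(w)\phi=0,
\end{equation}
where
\begin{align}
P&=\partial_t+\Psi_t+U\partial_x-\partial_x^2-(\partial_y+\Psi_y)^2,\notag\\
\calK(w)&=(b_0+\Delta w)(\partial_y+\Psi_y)
+\tfrac12(\Delta w_y-w_{ty})+Q(\nabla^2w).\label{K}
\end{align}
Here $Q$ is a polynomial of degree two in the second spatial derivatives of
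$w$, whose coefficients are fixed trigonometric polynomials. The purpose of $g$
is to make $\calK(w)$ free of $\partial_x$.

Let $(\omega,\xi)$, with $\xi=(n,k)$, be the variables dual to $(t,X)$, and set
\[
p=|\xi|^2-\tau^2+i\bigl(\omega+nU-2k\chi_y/h\bigr).
\]
On functions of $(t,y)$ we have
\begin{equation}\label{conj}
e^{-i(\omega t+\xi\cdot X)}Pe^{i(\omega t+\xi\cdot X)}
=p+\partial_t-2ik\partial_y+\bigl[(\chi/h)_t-(\partial_y+\Psi_y)^2\bigr].
\end{equation}
With the convention $\PB{\omega}{t}=\PB{k}{y}=1$, at $\xi=\pm\tau(1,\sigma h)$
one finds
\[
\PB{\Re p}{\Im p}=-4h\tau^2B,\qquad
B=\sigma^2\chi_{yy}-\tfrac12\sigma U_y-\tfrac12\gamma .
\]
The weight was chosen so that (\ref{hor}) holds over every point $(t,y)$, for a
suitable sign of $\sigma$:

\begin{lemma}\label{bracket}
There is $c_0>0$ such that $B\geq\gamma/4$ whenever $1\leq|\sigma|\leq2$ and
$\sigma U_y\leq4c_0$.
\end{lemma}
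\begin{proof}
We have $\sigma^2\chi_{yy}\geq\gamma-|\sigma U_y|/2$. Hence
$B\geq\gamma/2-\max(\sigma U_y,0)$, and we can take $c_0=\gamma/16$.
\end{proof}

We solve (\ref{eq}) for $t\geq t_1$, with $t_1$ large, by successive
approximation. We start from a sum of Gaussian pseudomodes covering the
$(t,y)$ cylinder, and decompose the error into wave packets. Packets on which
$p$ is large, and packets close in frequency to the pseudomodes, are removed by
changing $\phi$. Any other packet is cancelled by a term in $w$ that scatters a
pseudomode onto it. That term returns in every period. The main point is that
in the other periods it scatters the pseudomodes only into packets of the first
two kinds.

\subsection{Spaces of wave packets}\label{spaces}

Choose times $t^{(i)}\to\infty$ with
$t^{(i+1)}-t^{(i)}=(2\tau h^{1/2})^{-1}$, evaluated at $t^{(i)}$. At each of
these times choose $\lceil2\pi h^{-1/2}\rceil$ equally spaced values of $y$. We
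call the resulting points $q=(t_q,y_q)$ \emph{sites}. When a site is under
discussion, $\tau$ and $h$ denote the values $\tau_q$, $h_q$ at $t_q$, and we
use the local coordinates
\[
z=(s,Y)=\bigl(2\tau h^{1/2}(t-t_q),\ h^{-1/2}(y-y_q)\bigr).
\]
Fix a partition of unity $\{\vartheta_q(t,y)\}$ for large $t$ which, in these
coordinates, is bounded in $C^\infty$ and supported in $|z|\leq3$. The number
of sites with $\tau_q\leq\tau$ is $O(\tau^2)$. All identities between functions
are meant on $t\geq t_1$, and terms supported in $t<t_1$ are discarded.

\begin{definition}
A \emph{label} is a triple $\lambda=(q,\omega,\xi)$, with $\omega\in\bbR$ and
$\xi\in\bbZ\times\bbR$. A \emph{packet} with label $\lambda$ is a function
$b(z)e^{i(\omega t+\xi\cdot X)}$ with $b$ supported in
$|z|\leq\tau^{\delta/4}$. The \emph{atom} $e_\lambda$ is the packet with
$b=\vartheta_q$. We write $p(\lambda)=p(t_q,y_q,\omega,\xi)$.
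\end{definition}

The profiles $b$ are required to lie in a fixed bounded subset of
$\calS(\bbR^2)$. We take it large enough to contain the finitely many bounded
families that occur below. It depends only on $u^0$, $T$ and $\delta$.

The construction has one more parameter, a radius $R\geq3$. The letter $C$
denotes constants that depend only on $u^0$, $T$ and $\delta$, and \emph{not}
on $R$. We write $o(1)$ for quantities that tend to zero, uniformly over all
sites, as $t_1\to\infty$ with $R$ fixed. All statements are made for $t_1$
sufficiently large, depending on $R$.

\bigskip\noindent{\em Slopes.}

\smallskip
Call two sites \emph{close} if the discs $|z|\leq2R+20$ about them meet. The
number of sites close to a given one is bounded in terms of $R$. So for some
$r=r(R)$ we can assign to each site three distinct indices in $\{1,\ldots,r\}$,
in such a way that distinct close sites receive disjoint triples. Fix
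$\sigma_1,\ldots,\sigma_r\in[1,2]$ linearly independent over $\bbQ$, and put
\[
S=\{\pm\sigma_1,\ldots,\pm\sigma_r\},\qquad
\Xi_q=\{\pm\tau(\cos\sigma h,\ \sin\sigma h)\;;\;\sigma\in S\}.
\]
We call $\sigma=\sigma(\eta)$ the \emph{slope} of the corresponding point
$\eta\in\Xi_q$. Note that $\eta$ and $-\eta$ have the same slope. The
\emph{three slopes of $q$} are the three numbers $\sigma_i$ assigned to $q$,
taken with a common sign such that $\sigma U_y(q)\leq0$.

For $a\in\{0.7,\,0.9\}$ define
\[
D_a(\lambda)=\min_{\eta\in\Xi_q}\ \max\Bigl\{\frac{|\xi-\eta|}{\tau^a},\
\frac{\sigma(\eta)U_y(q)}{c_0}\Bigr\}.
\]

\begin{definition}
A label is \emph{elliptic} if $|p(\lambda)|\geq\tau^{1.7}$. A non-elliptic
label is \emph{twisted} if $D_{0.9}(\lambda)<4$, and \emph{resonant} otherwise.
\end{definition}

\medskip\noindent{\em Norms.}

\smallskip
Let $\eps(\tau)=\tau^{-F(\log\log\tau)}$, where $F\geq0$, $0\leq F'\leq1$ and
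$F\to\infty$. Then $\eps=O(\tau^{-\infty})$, and for large $\tau$
\begin{equation}\label{eps}
\eps(\tau^{2/3})\leq\eps(\tau)^{0.65},\qquad\eps(\tau^2)\leq\eps(\tau)^2,\qquad
|\log\eps(\tau)|\leq(\log\tau)^2.
\end{equation}
Any given function that is $O(\tau^{-\infty})$ is eventually smaller than
$\eps^2$, provided $F$ grows slowly enough. We fix $F$, independently of $t_1$,
so that this applies to two Fourier tails specified in the Appendix. Neither
tail depends on $F$.

Put $\ell(a)=\min\{1,\max\{0,a-1\}\}$, and define
$m(\lambda)=\eps(\tau)^{(a_1+a_2)/2}$, where
\[
a_1=\ell(D_{0.7}),\qquad
a_2=\ell(D_{0.9}/2)\,\Bigl(1-\ell\bigl(\tau^{-0.7}\bigl||\xi|-\tau\bigr|\bigr)\Bigr).
\]
This function is even in $\xi$, and $\eps\leq m\leq1$. Since
$D_{0.9}\leq D_{0.7}$, we read off:
\begin{itemize}
\item[(m1)] $m=1$ if $D_{0.7}\leq1$, and $m\leq\eps^{1/2}$ if $D_{0.7}\geq2$.
\item[(m2)] $m\geq\eps^{1/2}$ if $D_{0.9}\leq2$ or if
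$\bigl||\xi|-\tau\bigr|\geq2\tau^{0.7}$.
\item[(m3)] $m=\eps$ on resonant labels.
\end{itemize}
Errors and solutions will be measured, respectively, with the weights
\[
m_0=\tau h^{1/2}\,m,\qquad m_1=\frac{m}{1+|k|/(h\tau)}.
\]
For $i=0,1$, the \emph{$i$-size} of a countable sum $\sum c_\nu f_\nu$ of
packets with labels $\lambda_\nu$ is
\[
\sup_q\ \sum_{\lambda_\nu\text{ at }q}\frac{|c_\nu|}{m_i(\lambda_\nu)} .
\]
We let $\norm{f}_i$ be the infimum of the $i$-sizes of the representations of
$f$ as a sum of atoms. These are weighted versions of the Wiener-type norm of
Sj\"ostrand \cite{Sj}. Both are invariant under complex conjugation. The norm
$\norm{\phi}_1$ controls $\phi$ uniformly and $\phi_y$ locally uniformly.

\begin{lemma}\label{synth}
The weight $m$ changes by at most a factor $2$ if $\xi$ is moved by at most
$10\tau^{2/3}$ and the site is moved within $|z|\leq2\tau^{\delta/4}$. A sum of
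packets of $i$-size at most $1$ has norm $\norm{\cdot}_i\leq C$.
\end{lemma}

The proof is in the Appendix.

\section{Proofs}

\subsection{Pseudomodes}

We begin with the model operator. The next statement is the form of Lemma 3.1
of \cite{BU} that we need. What we add is uniformity in the constant $a$.

\begin{lemma}\label{model}
Let $L=\partial_s-i\sigma\partial_Y-\gamma s/2+i\beta Y$, where $\sigma\neq0$
and $\beta$ are real, and suppose that $B:=-\sigma\beta-\gamma/2>0$. Then $L$
annihilates the Gaussian
\[
G=\exp\Bigl(-\frac B4\Bigl(s^2+\frac{Y^2}{\sigma^2}\Bigr)
+i\,\frac{B+\gamma}{2\sigma}\,sY\Bigr).
\]
For $\vartheta\in C_0^\infty(\bbR^2)$ and $a\in\bbC$, the equation
$(L+a)b=\vartheta$ has a solution $b\in\calS(\bbR^2)$. It is bounded in $\calS$
uniformly for all $a\in\bbC$, for $\vartheta$ in a bounded set, and for
$(\sigma,\beta)$ in a compact set of admissible values.
\end{lemma}
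\begin{proof}
Differentiation gives $LG=0$. Hence
$G^{-1}(L+a)G=\partial_s-i\sigma\partial_Y+a$. Choose real $a',a''$ with
$ia'+\sigma a''=-a$. The last operator then has the fundamental solution
\[
E=\frac{e^{i(a's+a''Y)}}{2\pi|\sigma|\,(s-iY/\sigma)},
\]
whose modulus does not depend on $a$. Each derivative of $E*(\vartheta/G)$ is
therefore bounded uniformly in $a$. Take $b=G\cdot(E*(\vartheta/G))$.
\end{proof}

Let $\lambda$ be a label with $D_{0.9}(\lambda)<4$ and $n>0$. We attach to it
the operator $L_\lambda$ and the Gaussian $G_\lambda$ with parameters
\[
\sigma=\frac{k}{h\tau},\qquad\beta=\frac{n}{2\tau}U_y(q)-\sigma\chi_{yy}(q).
\]
Here $n/\tau=1+o(1)$, and $\sigma$ is within $o(1)$ of a slope to which Lemma
\ref{bracket} applies. So $B\geq\gamma/5$, and the parameters stay in a compact
set independent of $R$. Taylor expansion of $p$ in (\ref{conj}) gives, for a
packet with label $\lambda$,
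\begin{equation}\label{transport}
P\bigl(b\,e^{i(\omega t+\xi\cdot X)}\bigr)
=\bigl(p(\lambda)b+2\tau h^{1/2}L_\lambda b\bigr)e^{i(\omega t+\xi\cdot X)}
+h\tau\cdot(\text{packet}).
\end{equation}
Indeed, the terms of $p$ that are quadratic in $Y$ are $O(h\tau)$. The other
omitted terms, including the square bracket in (\ref{conj}), are $O(h^{-2})$.

\begin{proposition}\label{invert}
Let $f$ be a sum of elliptic and twisted atoms, of $0$-size at most $1$. Then
there is $v$ with $\norm{v}_1\leq C$ and $\norm{Pv+f}_0=o(1)$.
\end{proposition}
\begin{proof}
By Lemma \ref{synth} we may treat one atom at a time. For any label,
(\ref{conj}) shows that
\[
Pe_\lambda=p(\lambda)e_\lambda+h^{-1/2}(\tau+|\xi|)\cdot(\text{packet}).
\]
If $\lambda$ is elliptic then
$|p(\lambda)|\geq\max\{\tau^{1.7},|\xi|^2-\tau^2\}\geq\tau^{0.7}(\tau+|\xi|)/3$.
So $-e_\lambda/p(\lambda)$ has the required properties.

If $\lambda$ is twisted we may assume $n>0$, by conjugation. Use Lemma
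\ref{model} to solve
\[
\Bigl(L_\lambda+\frac{p(\lambda)}{2\tau h^{1/2}}\Bigr)b=-\vartheta_q .
\]
Cut $b$ off smoothly at $|z|\sim\tau^{\delta/4}$, and call the resulting packet
$v_\lambda$. The cutoff commutes with the constant $p(\lambda)$, so it produces
an error that is $O(\tau^{-\infty})$ in $\calS$. By (\ref{transport}),
\[
P\bigl(v_\lambda/(2\tau h^{1/2})\bigr)=-e_\lambda+h^{1/2}\cdot(\text{packet}).
\]
Since $|k|\leq3h\tau$, we have $m_0/(\tau h^{1/2})\leq4m_1$ at $\lambda$. This
gives the bound on $v$.
\end{proof}

We can now write down the approximate solution. For each site $q$ and each of
its three slopes $\sigma$, let $\alpha=(q,\omega_\alpha,\xi_\alpha)$ be the
label determined by
\[
n_\alpha=\lfloor\tau\cos\sigma h\rfloor,\qquad\sigma k_\alpha>0,\qquad
p(\alpha)=0 .
\]
We call $\sigma_\alpha=\sigma$ its slope. Note that
$\xi_\alpha=\tau(\cos\sigma h,\sin\sigma h)+O(1/h)$, so $m(\alpha)=1$ by (m1).
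Fix a cutoff $\zeta$ equal to $1$ on $|z|\leq1$ and supported in $|z|\leq2$.
Define the pseudomodes and their sum by
\[
\Phi_\alpha=\zeta(z/R)\,G_\alpha(z)\,e^{i(\omega_\alpha t+\xi_\alpha\cdot X)},
\qquad\phi_0=\sum_\alpha\bigl(\Phi_\alpha+\overline{\Phi_\alpha}\bigr).
\]
The functions $\zeta(z/R)G_\alpha$ and $R\,L_\alpha(\zeta(z/R)G_\alpha)$ are
bounded in $\calS$ independently of $R$. By (\ref{transport}) and Lemma
\ref{synth},
\begin{equation}\label{start}
\norm{\phi_0}_1\leq C,\qquad\norm{P\phi_0}_0\leq C/R+o(1).
\end{equation}
Also $|\Phi_\alpha|\geq1/C$ on $\supp\vartheta_q$.

\subsection{Periodic corrections}

To cancel a resonant atom we use one of the three pseudomodes at its site. The
next lemma tells us which. Fix an integer $J\geq22/(\gamma T)$.

\begin{lemma}\label{choice}
There is $c_1>0$, depending on $R$, with the following property. For every site
and every $\rho\in[-2,2]$, one of the three slopes $\sigma_\alpha$ of the site
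satisfies
\begin{equation}\label{dioph}
|(\sigma_\alpha-\sigma)\rho-\gamma Tj|\geq c_1\qquad
\text{for all }\sigma\in S\text{ and }0<|j|\leq J.
\end{equation}
\end{lemma}
\begin{proof}
There are finitely many triples. By compactness it is enough to show that, for
fixed $\rho$, the left side cannot have a zero for each of the three slopes.
Suppose it does. We then get three non-zero numbers $\sigma_\alpha-\sigma$ that
are rational multiples of each other. When expanded in the rational basis
$\sigma_1,\ldots,\sigma_r$, all three must involve the same basis elements.
Each involves at most two, and one of these is its own $|\sigma_\alpha|$. This
is impossible, since the three $|\sigma_\alpha|$ are distinct.
\end{proof}

Let $\lambda=(q,\omega,\xi)$ be a resonant label with $n\leq0$. Then
$\bigl||\xi|-\tau\bigr|\leq\tau^{0.7}$. Choose $\alpha$ at $q$ by Lemma
\ref{choice}, with $\rho=k/(n-\tau)$, and put
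\[
\mu=\xi-\xi_\alpha,\qquad\Gamma=-i|\mu|^2\bigl(k_\alpha+\tfrac12\mu_2\bigr).
\]
We have
\begin{equation}\label{mu}
\begin{gathered}
\tau\leq|\mu|\leq3\tau,\qquad\mu_1\leq-\tau/2,\qquad
\mu_2/\mu_1=\rho+o(1)\in[-2,2],\\
|\omega-\omega_\alpha|\leq2\tau^{1.7},\qquad|\Gamma|\geq\tau^{2.9}/2 .
\end{gathered}
\end{equation}
Only the last inequality needs comment. We have
$2k_\alpha+\mu_2=k_\alpha+k$. Suppose this were less than $\tau^{0.9}$ in
modulus. The vectors $\xi$ and $-\xi_\alpha$ are then both nearly horizontal,
point to the left, and have length $\tau+O(\tau^{0.7})$. It follows that
$|\xi+\xi_\alpha|<2\tau^{0.9}$. Hence $D_{0.9}(\lambda)<4$, and $\lambda$ is
not resonant.

\begin{definition}
Let $W_\lambda$ be the sum of the translates, by all multiples of $T$ in time,
of the function
\[
-\frac{e_\lambda}{\Gamma\,\Phi_\alpha}
=-\frac{\vartheta_q}{\Gamma\,G_\alpha}\,
e^{i((\omega-\omega_\alpha)t+\mu\cdot X)}.
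\]
A \emph{correction of size at most $a$} is a function
$w=\Re\sum c_\lambda W_\lambda$, where the labels are resonant with $n\leq0$,
and $\sum c_\lambda e_\lambda$ has $0$-size at most $a$.
\end{definition}

By (m3) and (\ref{mu}), a correction of size at most $a$ is smooth. For every
$l$ it satisfies
\begin{equation}\label{smooth}
\norm{w}_{C^l}\leq C_l\,a\sum_{t_q\geq t_1-1}\tau_q^{2l}\,\eps(\tau_q)=o(1)\,a .
\end{equation}

The next lemma is the reason why periodicity does no harm.

\begin{lemma}\label{nonres}
Let $W_\lambda$ be constructed at a site $q'$, with data $\alpha$ and $\mu$.
Suppose that the translate of $\supp\vartheta_{q'}$ by $jT$ meets
$\supp\vartheta_q$, and write $\tau=\tau_q$. Let $\eta\in\Xi_q$ satisfy
$\sigma(\eta)U_y(q)<2c_0$. Then $m\geq\eps^{1/2}$ at all labels at $q$ whose
frequency is within $3\tau^{0.7}$ of $\eta+\mu$, except possibly when
\begin{equation}\label{exc}
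j=0\quad\text{and}\quad\eta=\tau(\cos\sigma_\alpha h,\ \sin\sigma_\alpha h).
\end{equation}
\end{lemma}
\begin{proof}
Write $\tau'=\tau_{q'}$ and $h'=h_{q'}$, and let $\xi$ be the frequency of
$\lambda$. If $\tau'\leq\tau^{0.9}/4$, the labels in question have
$D_{0.9}\leq2$, and (m2) applies. So assume $\tau'>\tau^{0.9}/4$. By (m2) it
suffices to prove that
\begin{equation}\label{gap}
\bigl||\eta+\mu|^2-\tau^2\bigr|\geq\tau^{1.8}.
\end{equation}

Suppose first that $j=0$, so that $\tau'=\tau+O(1)$. Put $a=\tau\xi/|\xi|$, and
let $b$ be the vector in (\ref{exc}). Then $\eta+\mu=a-b+\eta+O(\tau^{0.7})$.
Any three plane vectors of length $\tau$ satisfy
\[
\bigl||a-b+\eta|^2-\tau^2\bigr|=\tau^{-1}\,|a-b|\;|\eta-b|\;|a+\eta| ,
\]
as one sees by regarding them as complex numbers and using
$\bar a=\tau^2/a$, and likewise for $b$ and $\eta$. Here $|a-b|\geq\tau$. Since
$\eta\neq b$, the distance $|\eta-b|$ is at least a fixed multiple of $h\tau$.
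Finally $\sigma(\eta)U_y(q')<4c_0$ and $D_{0.9}(\lambda)\geq4$, so
$|a+\eta|\geq3\tau^{0.9}$. The product is thus at least a multiple of
$h\tau^{1.9}$, and (\ref{gap}) follows.

Now let $j\neq0$. Put $b=\tau'(\cos\sigma_\alpha h',\sin\sigma_\alpha h')$ and
$\tau_+=\max(\tau,\tau')$. Since $|b+\mu|^2-|b|^2=O(\tau'^{\,1.7})$,
\[
|\eta+\mu|^2-\tau^2=2(\eta-b)\cdot\mu+O(\tau'^{\,1.7}).
\]
We claim that $|(\eta-b)\cdot\mu|$ is at least a fixed multiple of
$|\mu_1|\,\tau_+^{1-\delta}$. This implies (\ref{gap}), because
$|\mu_1|\geq\tau'/2$. By (\ref{mu}),
\[
|b\cdot\mu/\mu_1-\tau'|\leq5h'\tau',\qquad|\eta\cdot\mu/\mu_1\mp\tau|\leq5h\tau,
\]
where $\pm$ is the sign of the first component of $\eta$. If that sign is
negative the claim is clear, so let it be positive.

If $|j|>J$, then either $|\tau-\tau'|\geq\tau_+/2$, or the equation
$d\tau/dt=\gamma\tau^{1-\delta}$ gives
$|\tau-\tau'|\geq\gamma TJ\tau_+^{1-\delta}/2$. In both cases
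$|\tau-\tau'|\geq11\tau_+^{1-\delta}$, and the claim follows. If $0<|j|\leq J$,
then $\tau=\tau'(1+\gamma Tjh+o(h))$, and so
\[
(b-\eta)\cdot\mu/\mu_1
=h\tau\bigl[(\sigma_\alpha-\sigma(\eta))\rho-\gamma Tj+o(1)\bigr].
\]
In this case the claim follows from (\ref{dioph}).
\end{proof}

The total effect of a correction is as follows.

\begin{proposition}\label{control}
Let $w$ and $W=\Re\sum c_\lambda W_\lambda$ be corrections of sizes at most $a$
and $a'$, where $a,a'\leq1$. Then for all $v$
\begin{equation}\label{ca}
\norm{\calK(w)v}_0\leq\bigl(Ca+o(1)\bigr)\norm{v}_1 .
\end{equation}
If $\norm{v}_1\leq1$, then also
\begin{equation}\label{cb}
\Bigl\|\bigl(\calK(w+W)-\calK(w)\bigr)(\phi_0+v)
+\Re\sum c_\lambda e_\lambda\Bigr\|_0\leq\bigl(C\norm{v}_1+o(1)\bigr)\,a'.
\end{equation}
\end{proposition}

This is deduced from Lemma \ref{nonres} in the Appendix.

\subsection{Proof of Theorem \ref{I}}

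Let $C_1\geq1$ bound the constants in Propositions \ref{invert} and
\ref{control} and in (\ref{start}). It does not depend on $R$. Fix
$0<d_0\leq1/(16C_1^2)$, then $R\geq\max(3,2C_1/d_0)$, and finally a large
$t_1$. Put $d_i=2^{-i}d_0$.

We construct real functions $v_i$ with $\norm{v_i}_1\leq C_1d_i$, and
corrections $W_i$ of size at most $d_i$, such that
\[
\phi_i=\phi_0+\sum_{l<i}v_l,\qquad w_i=\sum_{l<i}W_l,\qquad
f_i=P\phi_i+\calK(w_i)\phi_i
\]
satisfy $\norm{f_i}_0<d_i$. For $i=0$ this holds by (\ref{start}) and
(\ref{ca}).

Suppose it holds for $i$. Since $f_i$ is real, it is the real part of a sum of
atoms of $0$-size at most $d_i$. Replacing terms by their conjugates, we may
assume that $n\leq0$ in every label. Write
\[
f_i=\Re f'+\Re\sum c_\lambda e_\lambda,
\]
where $f'$ contains the elliptic and twisted atoms and the remaining labels are
resonant. Let $v_i$ be the real part of the function that Proposition
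\ref{invert} associates with $f'$, and let $W_i=\Re\sum c_\lambda W_\lambda$.
Then
\[
f_{i+1}=\bigl[Pv_i+\Re f'\bigr]
+\Bigl[\bigl(\calK(w_{i+1})-\calK(w_i)\bigr)\phi_i+\Re\sum c_\lambda e_\lambda\Bigr]
+\calK(w_{i+1})v_i .
\]
We have $\norm{\phi_i-\phi_0}_1\leq2C_1d_0$, and $w_i$, $w_{i+1}$ have size at
most $2d_0$. The two propositions therefore give
\[
\norm{f_{i+1}}_0\leq\bigl(4C_1^2d_0+o(1)\bigr)d_i<d_{i+1},
\]
where the $o(1)$ is independent of $i$. This completes the induction.

By (\ref{smooth}) the $w_i$ converge in $C^\infty$ to a real $T$-periodic
function $w$. By the same estimate, the field $u$ in (\ref{uw}) is as close to
$u^0$ as we wish if $t_1$ is large. The $\phi_i$ and $\partial_y\phi_i$
converge locally uniformly, and $f_i\to0$ locally uniformly. So the limit
$\phi$ is bounded and solves (\ref{eq}) for $t>t_1$ in the sense of
distributions. Thus $\theta=e^{\Psi+g}\phi$ solves (\ref{ad}). It is smooth by
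parabolic regularity, and for some $c>0$
\[
|\theta|=O\bigl(\exp(-c\,t^{1+2/\delta})\bigr).
\]

Next we bound $\theta$ from below. Let $(t,y)\in\supp\vartheta_q$, and let
$\Phi_\alpha$ be a pseudomode at $q$. Any other pseudomode that is non-zero at
$(t,y)$ has a different value of $|\sigma|$. Since $h^2\tau\to\infty$, it also
has a different value of $n$. So the coefficient of $e^{in_\alpha x}$ in
$\phi_0(t,\cdot,y)$ has modulus at least $1/C$, whereas
$|\phi-\phi_0|\leq Cd_0$. These constants do not depend on $R$. If $d_0$ was
chosen small enough, it follows that $\int|\phi|^2dx\geq1/C$ for all $t\geq t_1$
and all $y$. Hence
\begin{equation}\label{lower}
\norm{e^\Psi\phi(t)}_{L^2}\geq C^{-1}\norm{e^{\Psi(t)}}_{L^2}>0 .
\end{equation}

By (m1), the part of $\phi(t)$ with $x$-frequencies $|n|<\tau/2$ is
$O(\eps^{1/2})$ pointwise. As $\Psi$ does not depend on $x$, (\ref{lower})
gives
\[
\norm{e^\Psi\phi(t)}_{H^{-1}}=O(\tau^{-1})\,\norm{e^\Psi\phi(t)}_{L^2}.
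\]
Multiplication by $e^{\pm g}$ is bounded on $L^2$ and on $H^{-1}$, uniformly in
$t$, so the same holds for $\theta$. Finally, $1/\delta\geq N$. Translating
time by a large multiple of $T$ gives the theorem. \qed

\subsection{Proof of Theorem \ref{II}}

Let $u$ and $\theta$ be as in Theorem \ref{I}, and put $\tilde u(t)=-u(-t)$.
The map $u\mapsto\tilde u$ is a homeomorphism of $\calV$, so these fields
$\tilde u$ are dense. If $\psi$ solves (\ref{ad}) with the field $\tilde u$,
integration by parts shows that $\langle\theta_1(t),\psi(T-t)\rangle$ is
constant for every solution $\theta_1$ with the field $u$. That is,
$M_{\tilde u}=M_u^*$.

Let $E$ be a generalized eigenspace of $M_{\tilde u}$ with non-zero eigenvalue.
It is finite-dimensional, and $M_{\tilde u}$ is invertible on it. For
$\psi\in E$ and $l\geq0$,
\[
\langle\theta(lT),\psi\rangle
=\bigl\langle\theta((l+j)T),\,(M_{\tilde u}|_E)^{-j}\psi\bigr\rangle
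\longrightarrow0\qquad(j\to\infty).
\]
So each $\theta(lT)$ is orthogonal to the initial values of all Floquet
solutions for $\tilde u$.

Suppose the $\theta(lT)$ spanned a finite-dimensional space. By the decay of
$\theta$, the operator $M_u$ would have spectral radius zero on that space, and
so would be nilpotent there. This contradicts $\theta(t)\neq0$. \qed

\section{Examples}

\subsection{The Kolmogorov flow}

Let $\kappa=1$ and $u^0=(\sin y,0)$. For fixed $n$, the operator
$-\Delta+u^0\cdot\nabla$ acts on the functions $e^{i(nx+ky)}$, $k\in\bbZ$, by a
tridiagonal matrix. Its diagonal entries are $n^2+k^2$ and its off-diagonal
entries are $\pm n/2$. This is a twisted Toeplitz matrix of the kind studied in
\cite{TC} and \cite{BU}, with symbol $n^2+k^2+in\sin y$. The twist condition
reads $nk\cos y<0$, which is the sign rule that we imposed on the slopes.

The weight of \S 2.1 has $\gamma=1/8$ and $\chi=\frac1{32}\cos2y$, so that
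\[
B=-\frac{\sigma}{2}\cos y-\frac{\sigma^2}{8}\cos2y-\frac1{16}.
\]
The first term is the twist. The second takes over near the critical points of
the shear, where the twist vanishes. The third is the price of letting the
decay rate increase with time.

\subsection{The fluid at rest}

For $u=0$ the monodromy operator is $e^{\kappa T\Delta}$. It is self-adjoint
and has an orthonormal basis of eigenvectors. Nevertheless, by Theorems \ref{I}
and \ref{II}, every $C^\infty$ neighborhood of zero contains flows for which
(A) fails and flows for which (B) fails. So no smallness condition on the
P\'eclet number restores Floquet theory. For a weak flow $\gamma$ is small, and
the solution that we construct starts at a correspondingly high frequency.

\section{Final Remarks}

\subsection{Other dimensions}

If $u$ and $\theta$ are as in Theorem \ref{I}, then $(u,0)$ and $\theta$ solve
(\ref{ad}) on $\bbT^2\times\bbT^{d-2}$. The proof of Theorem \ref{II} applies
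to this solution as it stands. Thus (A) and (B) fail for smooth periodic
incompressible flows on $\bbT^d$, for every $d\geq2$.

\subsection{Potentials}

The gain in Lemma \ref{bracket} comes entirely from the first-order term of the
equation. Our method therefore says nothing about
$\partial_t\theta=\Delta\theta+V\theta$ with a smooth time-periodic potential
$V$.

\appendix

\section{Estimates for sums of packets}

\noindent{\em Proof of Lemma \ref{synth}.}

\smallskip
Under the stated change of site, $t$ and $y$ move by $O(\tau^{-\delta/4})$,
while $\tau$ and the points of $\Xi_q$ move by $O(1)$. So $a_1$ and $a_2$
change by $O(\tau^{-\delta/4}+\tau^{-1/30})$, and $\eps$ changes by a factor
$1+o(1)$. The first assertion now follows from (\ref{eps}).

Let $f$ be a packet with label $(q,\omega,n,k)$, and write
$f=\sum_{q'}\vartheta_{q'}f$. For each $q'$, multiply the profile of $f$ by a
cutoff equal to $1$ on $\supp\vartheta_{q'}$, and expand it in a Fourier series
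on a square of fixed size in the coordinates at $q'$. This expresses $f$ as a
sum of atoms with labels $(q',\omega',n,k')$. For every $l$ the coefficients
satisfy
\[
\sum|c|\,\bigl(1+|z(q')|+h^{1/2}|k'-k|\bigr)^l\leq C_l .
\]
In particular, the sum of $|c|(1+|k'-k|)$ over the terms with
$|k'-k|>\tau^{0.6}$ is $O(\tau^{-\infty})$. This is the first of the two tails
mentioned in \S\ref{spaces}, so it is at most $\eps^2$. As $\eps\leq m\leq1$,
these terms contribute $o(1)$. For the other terms the old and new weights are
comparable, by the first assertion. The decay in $|z(q')|$ allows us to sum
over $q$ for fixed $q'$. \qed

\bigskip\noindent{\em Proof of Proposition \ref{control}.}

\smallskip
By (\ref{K}), the operators $\calK(w)$ and $\calK(w+W)-\calK(w)$ are finite
sums of products. Each product consists of a fixed trigonometric polynomial, at
most two factors that are derivatives of corrections, and one of the operators
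$1$, $\partial_y+\Psi_y$. The derivatives have order at most three. In
$\calK(w+W)-\calK(w)$ at least one factor comes from $W$. Our bounds will be
linear in each factor, so for the moment we normalize all sizes to $1$.

We apply such a product to a sum of atoms of $1$-size at most $1$. Fix a site
$q$, write $\tau=\tau_q$ and $\eps=\eps(\tau)$, and let $e$ be one of the atoms
at $q$, with frequency $\xi=(n,k)$. Then
\begin{equation}\label{dy}
(\partial_y+\Psi_y)e=ik\,e+h^{-1}\cdot(\text{packet with the same label}).
\end{equation}
We expand the other factors in Fourier series on $(\bbR/T\bbZ)\times\bbT^2$.
Each exponential turns a packet at $q$ into a packet at $q$ with shifted
frequency. By Lemma \ref{synth} it is enough to bound the $0$-size of the
resulting sum. We use the word \emph{mass} for the sum of the absolute values
of the coefficients. Since $m\geq\eps$, terms of total mass $O(\eps^{1.05})$ at
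each site have $0$-size $o(1)$. We call them negligible.

\medskip
Only those $W_\lambda$ whose support meets $\supp\vartheta_q$ matter. Their
conjugates are treated in the same way, by symmetry. Let $W_\lambda$ be
constructed at $q'$, with parameters $\tau'$, $h'$ and central time frequency
$\varpi$, so that $|\varpi|\leq2\tau'^{\,1.7}$. Its $x$-frequency is $\mu_1$.
The profiles $\vartheta_{q'}/G_\alpha$ are bounded in $C_0^\infty$, so its
Fourier coefficients satisfy, for all $l$,
\begin{equation}\label{fourier}
\sum_{\tilde\omega,\tilde k}|\widehat W_\lambda(\tilde\omega,\tilde k)|
\Bigl(1+\frac{|\tilde\omega-\varpi|}{\tau'h'^{1/2}}
+h'^{1/2}|\tilde k-\mu_2|\Bigr)^l\leq\frac{C_l}{|\Gamma|}.
\end{equation}
By (m3) and the count of sites, there is a constant $C$ with the following
property. For large $\tau_*$, the part of a correction coming from sites with
$\tau'\geq\tau_*$ has mass at most $\tau_*^C\eps(\tau_*)$, and so do its
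derivatives of order at most three.

By (\ref{eps}), the part with $\tau'>\tau^2$ therefore produces negligible
terms. For $\tau'\leq\tau^2$, consider the Fourier components with
$|\tilde k-\mu_2|>\tau^{0.6}$. By (\ref{fourier}), using only $\eps(\tau')\leq1$,
they and their derivatives have total mass $O(\tau^{-\infty})$. This is the
second tail mentioned in \S\ref{spaces}, and it too produces negligible terms.
What remains of each factor splits into two parts:
\begin{itemize}
\item The \emph{low} part, where $\tau'\leq\tau^{2/3}$. It has mass at most $C$
and spatial frequencies at most $4\tau^{2/3}$.
\item The \emph{high} part, where $\tau^{2/3}<\tau'\leq\tau^2$. It has mass
$O(\eps^{0.6})$, by (\ref{eps}).
\end{itemize}
There are five kinds of terms.

\smallskip
(1) \emph{No factor is high.} The frequency of $e$ is shifted by at most
$10\tau^{2/3}$, so $m$ changes by at most a factor $2$. By (\ref{dy}) and the
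definition of $m_1$, these terms have $0$-size at most
$\sup Ch\tau/(\tau h^{1/2})=o(1)$.

\smallskip
(2) \emph{Two factors are high.} The mass is $O(\tau\eps^{1.2})$, which is
negligible.

\smallskip
(3) \emph{One factor is high, and $e$ has $D_{0.7}\geq2$.} By (m1) the mass is
$O(\tau\eps^{1.1})$, which is negligible.

\smallskip
In the remaining cases one factor is high, and comes from some $W_\lambda$, and
$e$ has $D_{0.7}<2$. So there is $\eta\in\Xi_q$ with $|\xi-\eta|<2\tau^{0.7}$
and $\sigma(\eta)U_y(q)<2c_0$. The frequency of the product is within
$3\tau^{0.7}$ of $\eta+\mu$.

\smallskip
(4) \emph{Condition (\ref{exc}) fails.} The mass is $O(\tau\eps^{0.6})$. By
Lemma \ref{nonres} it lies where $m\geq\eps^{1/2}$. So the $0$-size is $o(1)$.

\smallskip
(5) \emph{Condition (\ref{exc}) holds.} Then $q'$ is one of at most $C$ sites
adjacent to $q$, and $k=k_\alpha+O(\tau^{0.7})$. Consider first the part
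$\Delta W_\lambda\,(\partial_y+\Psi_y)+\frac12\Delta\partial_yW_\lambda$ of
(\ref{K}). By (\ref{dy}), a Fourier component of $W_\lambda$ with spatial
frequency $\tilde\mu$ acts on $e$ with the coefficient
\[
-i|\tilde\mu|^2\bigl(k+\tfrac12\tilde\mu_2\bigr)=\Gamma+O(\tau^{2.7}),
\]
up to a packet with coefficient $O(\tau^2/h)$. By (\ref{fourier}), the term
$\partial_t\partial_yW_\lambda$ has mass $O(\tau^{2.7})/|\Gamma|$. The terms
coming from $Q$ have mass $O(\tau^2)/|\Gamma|$. Since
$|\Gamma|\geq\tau^{2.9}/2$, the terms of this kind add up to
\begin{equation}\label{main}
\Gamma W_\lambda\,e=-\frac{e_\lambda}{\Phi_\alpha}\,e,
\end{equation}
plus terms of mass $O(\tau^{-0.2})$. The function (\ref{main}) has mass at most
$C$, by (\ref{fourier}). For a correction of size at most $a$, the coefficients
$c_\lambda$ at each $q'$ have total mass at most $Ca\tau h^{1/2}\eps$. The
atoms $e$ at $q$ have total mass at most $1$, and $m_0\geq\tau h^{1/2}\eps$. So
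the terms (\ref{main}) have $0$-size at most $Ca$, and the others have $0$-size
$o(1)\,a$.

\medskip
This proves (\ref{ca}). It also shows that the contribution of $v$ to
(\ref{cb}) is at most $(C+o(1))\norm{v}_1a'$.

For $\phi_0$ we use the expansion into atoms from the proof of Lemma
\ref{synth}. Its tails produce negligible terms. Distinct pseudomodes at close
sites have different slopes. So, for given $\lambda$, the atoms that fall under
(5) are exactly those atoms of $\Phi_\alpha$ that meet the support of
$e_\lambda$. Summing (\ref{main}) over them gives $-e_\lambda$. In the same way
$\overline{W_\lambda}$ and $\overline{\Phi_\alpha}$ give
$-\overline{e_\lambda}$. The contribution of $\phi_0$ is therefore
$-\Re\sum c_\lambda e_\lambda$, up to an error of norm $o(1)\,a'$. This proves
(\ref{cb}). \qed

\end{document}
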